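\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{plain}
\newtheorem*{mainresult}{Optimality Theorem (Theorem \ref{th:main})}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\U}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\On}{\mathrm{On}}
\newcommand{\Off}{\mathrm{Off}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}

\title{Witnessed Cells and Online Quadratic Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In stochastic online matching, $n$ requests drawn independently from a
probability measure must be assigned, one at a time, to $n$ servers in
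a metric space. When an assignment costs the distance, a constant
competitive ratio was recently shown to be achievable. When it costs
the squared distance, no such ratio exists, and the offline optimum no
longer tells how well an online algorithm can do. We determine the
optimal online cost in this case, up to an absolute constant, for every
metric space, every distribution and every set of servers. A
polynomial-time algorithm that does not know the distribution attains
it. We also find the optimal competitive ratio for every power $p\ge1$
of the distance. The proofs replace the points of a sample by the
barycenters of cells that they witness.
\end{abstract}

\maketitle

\section{Introduction}

Online matching in a metric space asks to assign each arriving request,
immediately and irrevocably, to a free server. Against an adversary,
the best deterministic competitive ratio for $n$ servers is $2n-1$
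\cite{KP,KMV}. For requests in random order the best ratio is
$\Theta(\log n)$ \cite{Rag}. Gupta, Guruganesh, Peng and Wajc
\cite{GGPW} considered independent requests from a known distribution,
and proved that their algorithm \textsc{Fair-Bias} has ratio
$O((\log\log\log n)^2)$. Harada \cite{Har} obtained the same bound for
an unknown distribution. Very recently, three papers
\cite{FMV,FK,Eleven} brought the ratio down to a constant, which holds
even when the distribution is unknown \cite{FK}.

These results compare the algorithm with the best offline matching, and
they assume that the cost satisfies the triangle inequality. Without it
the ratio can be exponential \cite{GGPW}. A basic cost that violates
the inequality is the \emph{squared} distance. It penalizes long trips,
and in $\R^d$ minimizing it is the same as maximizing the sum of inner
products between matched vectors. For this cost the offline optimum is
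too optimistic. With uniform requests and evenly spaced servers on an
interval it is bounded, while every online algorithm pays
$\Omega(\log n)$.

Chen, Kanoria, Kumar and Zhang \cite{CKKZ} studied such costs for
random servers. The cost of their algorithm is the sum, over $t\le n$,
of the offline cost per request in an instance of size $t$. This is
optimal when the total offline cost grows like a positive power of $n$.
Otherwise it can exceed the offline cost by a logarithmic factor, and
one has to decide whether the algorithm or the benchmark is at fault.
Logarithmic lower bounds exist for particular distributions
\cite{CKKZ,Bray}, but we know of none that applies in general. To our
knowledge the order of the optimal cost was undetermined even for
uniform points in a square, where the offline cost is of order $\log n$
and the algorithm pays $\log^2 n$.

\paragraph{Witnesses}
Our tool has an analogue in geometric inference. The $k$-distance to a point
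cloud is a minimum over the barycenters of all groups of $k$ points,
each weighted by the spread of its group. Guibas, M\'erigot and Morozov
\cite{GMM} let every data point \emph{witness} a single group, its
nearest neighbors, and keep only the barycenters of those groups. They
bound the error through the Wasserstein distance between the sample and
the underlying measure.

We borrow their terminology for a construction that differs in two ways. The groups, which we call
cells, are balanced so that together they use the mass of the measure
exactly once. The barycenter of a cell is taken in the space of
measures, where it makes sense for any metric. Exchanging sample points
for the barycenters they witness has an error that is again a
Wasserstein distance. What we gain is that barycenters, unlike points,
can be recovered from a much larger sample by a conditional
expectation. This lets us compare samples of very different sizes.

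\paragraph{Contributions}
We work under the following hypotheses.
\begin{itemize}
\item[(H1)] The space $(X,d)$ is complete and separable. Assigning a
  request $x$ to a server $s$ costs $d(x,s)^p$, where $p\ge1$.
\item[(H2)] The set $S$ of $n$ servers is arbitrary, and several
  servers may share a location. We write $\nu$ for the uniform measure
  on $S$.
\item[(H3)] The $n$ requests are drawn independently from a probability
  measure $\mu$ with finite $p$-th moment.
\end{itemize}
Let $\On$ be the infimum of the expected cost over all online
algorithms, which may know $\mu$ and have unlimited computing power.
Let $\W$ be the Wasserstein distance of order $p$, let $\mu_t$ be the
empirical measure of $t$ independent samples from $\mu$, and put
\begin{equation}\label{eq:B}
 B = n\,\W(\mu,\nu)^p+\sum_{t=1}^n \E\,\W(\mu_t,\mu)^p .
\end{equation}

\begin{mainresult}
Assume \textup{(H1)--(H3)} with $1\le p\le 2$. There is a
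polynomial-time online algorithm, which uses no information about
$\mu$, whose expected cost $\Alg$ satisfies
\[ 10^{-8}\,B\;\le\;\On\;\le\;\Alg\;\le\;27\,B . \]
\end{mainresult}

The main case is $p=2$, and the main point is the first inequality. It
holds instance by instance, with no assumption on dimension, density or
rate of convergence. For uniform points in the square it shows that the
optimal online cost is $\Theta(\log^2 n)$. We have not tried to
optimize the constants.

The same construction gives two results for all $p\ge1$. The Scaling
Theorem~\ref{th:scaling} states that
$\sqrt t\,(\E\,\W(\mu_t,\mu)^p)^{1/p}$ is increasing in $t$ up to a
factor $8p$, for every measure on every space. The Competitive Ratio
Theorem~\ref{th:ratio} deduces that the optimal competitive ratio is
$\Theta(1)$ for $p<2$, $\Theta(\log n)$ for $p=2$, and
$\Theta(n^{p/2-1})$ for $p>2$. For $p=1$ the constant ratio is due to
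\cite{FMV,FK,Eleven}, and we claim no priority for any of our
statements in that case. Nor do we claim the algorithm, which is a
sample-based form of \textsc{Fair-Bias}.

\paragraph{Outline}
Section~\ref{sec:background} collects elementary facts.
Section~\ref{sec:cells} introduces witnessed cells and proves the
Scaling Theorem. Section~\ref{sec:lower} uses them to bound the cost of
every online algorithm from below. Section~\ref{sec:algorithm} analyzes
the algorithm and assembles the main results, and
Section~\ref{sec:discussion} gives examples.

\section{Background}\label{sec:background}

The exponent $p\ge1$ is fixed, and all measures have finite $p$-th
moment. For a real random variable $Z$ we write
$\norm{Z}=(\E|Z|^p)^{1/p}$.

\subsection{Wasserstein distance}
For non-negative measures $\alpha,\beta$ of equal mass, let
$\T(\alpha,\beta)$ be the minimum of $\int d(x,y)^p\,\mathrm d\pi$ over
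the transport plans $\pi$ between them, and let $\W=\T^{1/p}$. We use
the following standard facts \cite[Chapters 4 and 6]{Vil}. The function
$\W$ satisfies the triangle inequality. Finitely supported probability
measures are dense for $\W$. For $c\ge0$,
\[
 \T(c\alpha,c\beta)=c\,\T(\alpha,\beta),\qquad
 \T(\alpha+\alpha',\beta+\beta')\le\T(\alpha,\beta)+\T(\alpha',\beta').
\]
Finally, random measures satisfy Jensen's inequality
$\T(\E\alpha,\E\beta)\le\E\,\T(\alpha,\beta)$, as well as its
conditional version.

The next lemma is an elementary relative of the comparison between the
quadratic Wasserstein distance and the $\dot H^{-1}$ norm \cite{Pey}.

\begin{lemma}[Dilution]\label{lem:dilution}
For probability measures $\alpha,\mu$ and $0<\theta\le1$,
\[ \W(\alpha,\mu)\le\frac p\theta\,
   \W\big((1-\theta)\mu+\theta\alpha,\ \mu\big). \]
\end{lemma}

\begin{proof}
Put $\alpha_\theta=(1-\theta)\mu+\theta\alpha$. By subadditivity,
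$\T(\alpha,\alpha_\theta)\le(1-\theta)\T(\alpha,\mu)$. Hence
$\W(\alpha,\mu)\le(1-\theta)^{1/p}\W(\alpha,\mu)+\W(\alpha_\theta,\mu)$.
The claim follows from $(1-\theta)^{1/p}\le1-\theta/p$.
\end{proof}

\subsection{Empirical measures}
The \emph{sampling error} of $\mu$ is
$w_\mu(t)=\norm{\W(\mu_t,\mu)}$. We omit the subscript when the measure
is $\mu$. For a finite labeled set of points $A$, we write $\U_A$ for
the uniform probability measure on $A$.

\begin{lemma}[Sampling]\label{lem:sampling}
The sampling error has the following properties.
\begin{itemize}
\item[(i)] The sequence $w(t)$ is non-increasing.
\item[(ii)] For probability measures $\mu,\mu'$, one has
  $|w_\mu(t)-w_{\mu'}(t)|\le2\W(\mu,\mu')$.
\item[(iii)] If $\xi$ is a random probability measure independent of
  $\mu_t$, then $w(t)\le2\norm{\W(\mu_t,\xi)}$.
\item[(iv)] If $A$ is a uniformly random $t$-subset of $S$, then
  $\norm{\W(\U_A,\nu)}\le w_\nu(t)$.
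\end{itemize}
\end{lemma}

\begin{proof}
(i) The measure $\mu_{t+1}$ is the average of the $t+1$ empirical
measures obtained by omitting one point, and $\T$ is convex.

(ii) Drawing $t$ independent pairs from an optimal plan gives empirical
measures with $\norm{\W(\mu_t,\mu'_t)}\le\W(\mu,\mu')$. Apply the
triangle inequality.

(iii) Jensen's inequality given $\xi$ yields
$\norm{\W(\mu,\xi)}\le\norm{\W(\mu_t,\xi)}$. Apply the triangle
inequality.

(iv) This is Hoeffding's comparison \cite{Hoe}. Draw $t$ servers with
replacement, and complete the set of distinct ones uniformly at random
to a $t$-subset $A$. By symmetry $A$ is uniform and
$\E[\nu_t\mid A]=\U_A$. Apply Jensen's inequality.
\end{proof}

\subsection{Online matching}
An \emph{online algorithm} assigns the $t$-th request to a server not
used before. Its choice is a function of the first $t$ requests and of
a random seed independent of the requests. The expected cost of the
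best offline matching is $\Off=n\,\E\,\T(\mu_n,\nu)$, by Birkhoff's
theorem, and $\Off\le\On$.

\begin{lemma}[Elementary Bound]\label{lem:elementary}
One has $n\,\T(\mu,\nu)\le\Off$ and $n\,w(n)^p\le2^p\,\Off$. Moreover,
$t\,w(t)^p\le2^p\,\On$ for every $t\le n$.
\end{lemma}

\begin{proof}
The first inequality is Jensen's, and the second is
Lemma~\ref{lem:sampling}(iii) with $\xi=\nu$. For the third, let $\xi$
be the uniform measure on the $t$ servers that are free before the last
$t$ requests arrive. It is independent of those requests. If $\mu_t$ is
their empirical measure, serving them costs at least
$t\,\T(\mu_t,\xi)$, and Lemma~\ref{lem:sampling}(iii) applies again.
\end{proof}

\section{Witnessed Cells}\label{sec:cells}

This section relates the sampling error to a quantity defined by
barycenters, and then shows how to detect those barycenters in a large
sample. Up to Theorem~\ref{th:scaling}, the measure $\mu$ is finitely
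supported.

\subsection{Cells and barycenters}
Identify each point with its Dirac mass. A group of points, described
by a probability measure $\gamma$, then has barycenter
$\int\delta_x\,\mathrm d\gamma(x)=\gamma$. We therefore use one symbol
for a cell and for its barycenter.

\begin{definition}
A \emph{$k$-splitting} of $\mu$ is a family of $2k$ probability
measures $\gamma_1^+,\gamma_1^-,\dots,\gamma_k^+,\gamma_k^-$, called
\emph{cells}, whose average is $\mu$. For $\eps\in\{+,-\}^k$ put
\[ \gamma^\eps=\frac1k\sum_{i=1}^k\gamma_i^{\eps_i}. \]
The \emph{barycentric error} $h(k)$ is the supremum of
$\norm{\W(\gamma^\eps,\mu)}$ over all $k$-splittings, where $\eps$ is
uniformly random.
\end{definition}

Note that $\gamma^\eps+\gamma^{-\eps}=2\mu$, so that
$\gamma^\eps\le2\mu$.

\begin{definition}
Given $2k$ points $y_i^\pm$, fix an optimal plan from their uniform
measure to $\mu$. The cell $\gamma_i^\pm$ \emph{witnessed} by $y_i^\pm$
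is the mass that this plan sends from $y_i^\pm$, multiplied by $2k$.
Its \emph{weight} is $\T(\delta_{y_i^\pm},\gamma_i^\pm)$.
\end{definition}

The witnessed cells form a $k$-splitting, and their average weight is
the cost of the plan. To compare with \cite{GMM}, take $p=2$ and
$X=\R^d$. A witness that ignored the others would take the nearest mass
$1/(2k)$, and its weight would be its squared distance to the measure
$\mu$ in the sense of \cite{CCM}. Requiring the witnesses to share the
mass replaces these balls by the cells of a power diagram \cite{AHA}.

\begin{lemma}[Witness]\label{lem:witness}
For every $k\ge1$, $\ w(k)\le w(2k)+h(k)$.
\end{lemma}

\begin{proof}
Draw the $2k$ witnesses independently from $\mu$, let $\mu_{2k}$ be
their uniform measure, and draw $\eps$ independently of them. The
selected witnesses $y_1^{\eps_1},\dots,y_k^{\eps_k}$ are $k$
independent samples from $\mu$. Call their uniform measure $\mu_k$.
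Replacing each of them by its cell gives
\[ \T(\mu_k,\gamma^\eps)\le
   \frac1k\sum_{i=1}^k\T\big(\delta_{y_i^{\eps_i}},\gamma_i^{\eps_i}\big). \]
The mean of the right side over $\eps$ is the average weight, which is
$\T(\mu_{2k},\mu)$. Thus $\norm{\W(\mu_k,\gamma^\eps)}\le w(2k)$. Given
the witnesses, the splitting is fixed and $\eps$ is uniform, so
$\norm{\W(\gamma^\eps,\mu)}\le h(k)$. Add the two bounds.
\end{proof}

\subsection{Detecting barycenters in a sample}
Fix a $k$-splitting and an integer $m\ge k$. Generate $m$ independent
samples from $\mu$ in two stages, as in \cite[Section 5]{GMM}: for each
sample, choose one of the $2k$ cells uniformly, then draw a point from
it. Let $N_i^\pm$ count the choices of the cell $\gamma_i^\pm$. The
\emph{majority sign} $\eps_i$ is the sign of $D_i=N_i^+-N_i^-$, with
ties decided by independent fair coins. Conditioning on the most
requested locations is an idea of \cite{GGPW}; here we apply it to
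cells.

\begin{lemma}[Majority]\label{lem:majority}
The vector $\eps$ of majority signs is uniform, and
\[ \E[\mu_m\mid\eps]=(1-\theta)\mu+\theta\gamma^\eps \]
for a number $\theta$ with $\frac12\sqrt{k/m}\le\theta\le1$.
\end{lemma}

\begin{proof}
Exchanging the two labels of the $i$-th pair and reversing its coin
preserves the joint law of the counts and coins. It flips $\eps_i$ and
fixes the other signs, all the $|D_l|$, and all the sums $N_l^++N_l^-$.
So $\eps$ is uniform and independent of these absolute values and sums.
With $\Delta=\E|D_1|$ we get
\[ \E[N_i^{\eps_i}\mid\eps]=\frac m{2k}+\frac\Delta2,\qquad
   \E[N_i^{-\eps_i}\mid\eps]=\frac m{2k}-\frac\Delta2 . \]
Given the chosen cells and the coins, each point has the law of its
cell. Therefore
\[ \E[m\mu_m\mid\eps]=m\mu+\frac{k\Delta}2(\gamma^\eps-\gamma^{-\eps})
   =m\mu+k\Delta(\gamma^\eps-\mu), \]
which is the claim with $\theta=k\Delta/m$.

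Since $\sum_i|D_i|\le m$, we have $\theta\le1$. The variable $D_1$ is a
sum of $m$ independent symmetric variables with values in $\{-1,0,1\}$.
Its variance is $v=m/k\ge1$, and $\E D_1^4\le v+3v^2\le4v^2$.
H\"older's inequality gives
$\Delta\ge(\E D_1^2)^{3/2}(\E D_1^4)^{-1/2}\ge\sqrt v/2$, which is the
lower bound on $\theta$.
\end{proof}

\paragraph{General scaling bound}
Together, the two lemmas limit how fast the sampling error can decrease
between any two sample sizes.

\begin{theorem}[Scaling]\label{th:scaling}
For every $p\ge1$, every probability measure $\mu$ on $X$ with finite
$p$-th moment, and all $1\le k\le n$,
\[ \sqrt k\,w(k)\le 8p\,\sqrt n\,w(n). \]
\end{theorem}

\begin{proof}
By density and Lemma~\ref{lem:sampling}(ii), we may assume that $\mu$
is finitely supported. Take any $k$-splitting and apply the Majority
Lemma with $m=n$. Jensen's inequality given $\eps$ yields
$\norm{\W((1-\theta)\mu+\theta\gamma^\eps,\mu)}\le w(n)$. By the
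Dilution Lemma,
\[ h(k)\le 2p\sqrt{n/k}\;w(n)\qquad\text{for all }k\le n. \]
Let $r$ be the least integer with $2^rk>n$. Applying the Witness Lemma
$r$ times, and using $w(2^rk)\le w(n)$, we obtain
\[ w(k)\le w(n)+\sum_{i=0}^{r-1}h(2^ik)
   \le\Big(1+2p\sum_{i\ge0}2^{-i/2}\Big)\sqrt{n/k}\;w(n). \]
The factor in parentheses is at most $1+7p\le8p$.
\end{proof}

\section{Cost of an Online Algorithm}\label{sec:lower}

The Elementary Bound says that an online algorithm pays at least the
largest of the numbers $2^l\,w(2^l)^p$, up to a constant. The main
theorem of this section says that it pays their sum.

\begin{theorem}[Online Bound]\label{th:lower}
Assume \textup{(H1)--(H3)} with $1\le p\le2$. If an online algorithm
has expected cost $V$, then
\[ \sum_{t=1}^n w(t)^p\le 2\cdot10^7\;V . \]
\end{theorem}

The majority signs of a block of requests create an imbalance that
earlier decisions cannot anticipate. The algorithm has to repair it
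during that block or later, and later blocks offer fewer requests over
which to spread the repair. Two auxiliary lemmas make this precise.

\subsection{Combining transport plans}
The first lemma turns a linear identity between measures into a bound
on a Wasserstein distance. It is a discrete counterpart of the dynamic
formulation of optimal transport \cite{BB}. No condition is placed on
the measures $b_\ell,b'_\ell$, which will describe servers.

\begin{lemma}[Interleaving]\label{lem:interleaving}
Let $\mu,\mu'$ be probability measures with $\mu'\ge\mu/2$, and suppose
that
\[ \mu'-\mu=\sum_\ell\big[(b_\ell-a_\ell)-(b'_\ell-a'_\ell)\big], \]
where the sum is finite and, for each $\ell$, the four measures are
non-negative and have the same mass. Suppose that $a_\ell\le M_\ell\mu$
and $a'_\ell\le M_\ell\mu$. If $L_\ell$ are positive integers with
$\sum_\ell M_\ell/L_\ell\le1/4$, then
\[ \W(\mu,\mu')\le\sum_\ell L_\ell^{1-1/p}
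   \big(\W(a_\ell,b_\ell)+\W(a'_\ell,b'_\ell)\big). \]
\end{lemma}

\begin{proof}
Consider the measure
\[ \rho=\mu+\sum_\ell u_\ell(b_\ell-a_\ell)
        -\sum_\ell v_\ell(b'_\ell-a'_\ell). \]
It equals $\mu$ when all the parameters $u_\ell,v_\ell$ are $0$, and
$\mu'$ when they are all $1$. Let a clock $s$ run from $0$ to $1$. We
increase $u_\ell$ by $1/L_\ell$ at the times
$0,1/L_\ell,\dots,1-1/L_\ell$, and we increase $v_\ell$ by $1/L_\ell$
at the times $1/L_\ell,\dots,1$. Simultaneous steps are performed one
by one, in any order. Throughout, $u_\ell-s$ and $s-v_\ell$ lie in
$[0,1/L_\ell]$. Write
\[ \rho=(1-s)\mu+s\mu'+\sum_\ell(u_\ell-s)(b_\ell-a_\ell)
        +\sum_\ell(s-v_\ell)(b'_\ell-a'_\ell). \]
The first two terms add up to at least $\mu/2$. The terms containing
$a_\ell$ or $a'_\ell$ subtract at most
$2\sum_\ell(M_\ell/L_\ell)\mu\le\mu/2$. Hence
\begin{equation}\label{eq:positive}
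 \rho\ge\sum_\ell(u_\ell-s)\,b_\ell+\sum_\ell(s-v_\ell)\,b'_\ell\ge0 .
\end{equation}

Just after a step of $u_\ell$, inequality \eqref{eq:positive} gives
$\rho\ge b_\ell/L_\ell$. The step therefore changes
$\rho_0+a_\ell/L_\ell$ into $\rho_0+b_\ell/L_\ell$ for some
$\rho_0\ge0$, and it moves $\rho$ by a distance of at most
$L_\ell^{-1/p}\W(a_\ell,b_\ell)$. Just before a step of $v_\ell$, the
same inequality gives $\rho\ge b'_\ell/L_\ell$. That step changes
$\rho_0+b'_\ell/L_\ell$ into $\rho_0+a'_\ell/L_\ell$ for some
$\rho_0\ge0$, and it moves $\rho$ by at most
$L_\ell^{-1/p}\W(a'_\ell,b'_\ell)$. Each parameter makes $L_\ell$
steps, and the triangle inequality concludes.
\end{proof}

\subsection{Bounds}
Let $1\le p\le2$, let $\mu$ be finitely supported, and fix an online
algorithm of expected cost $V$. Let $J$ be the largest integer with
$2^{J+1}-1\le n$. We cut the last $2^{J+1}-1$ requests into consecutive
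\emph{blocks}, numbered backwards in time. Block $0$ is the last
request, block $1$ consists of the two requests before it, and block
$i\le J$ has $2^i$ requests. Let $c_i$ be the expected cost paid in
block $i$, and put
\[ A_j=\sum_{i=0}^j2^{(i-j)/4}\,c_i^{1/p}. \]
We have $\sum_ic_i\le V$ and $\sum_{r\ge0}2^{-r/4}\le7$, so Young's
convolution inequality gives
\begin{equation}\label{eq:young}
 \Big(\sum_{j=0}^JA_j^p\Big)^{1/p}\le7\,V^{1/p}.
\end{equation}

\begin{lemma}[Response]\label{lem:response}
Let $0\le j\le J$ and $1\le k\le m=2^j$. Then
\[ k^{1/p}\,h(k)\le64\,A_j+8\,(k/m)^{1/4}\,V^{1/p}. \]
\end{lemma}

\begin{proof}
Fix a $k$-splitting. Generate the $m$ requests of block $j$ in two
stages, and let $\eps$ and $\theta$ be as in the Majority Lemma. The
signs $\eps$ are independent of the seed and of all the requests
outside block $j$.

For $i\le j$, let $R_i$ be the sum of the Dirac masses at the requests
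of block $i$, and let $Z_i$ be the corresponding sum for the servers
assigned to them. Define
\[ \alpha_i=\E[R_i\mid\eps],\quad \beta_i=\E[Z_i\mid\eps],\quad
   \bar\alpha_i=\E R_i=2^i\mu,\quad \bar\beta_i=\E Z_i . \]
Block $i$ costs at least $\T(R_i,Z_i)$, so Jensen's inequality gives
\begin{equation}\label{eq:blockcost}
 \T(\bar\alpha_i,\bar\beta_i)\le c_i,\qquad
 \E\,\T(\alpha_i,\beta_i)\le c_i .
\end{equation}
For $i<j$ we have $\alpha_i=\bar\alpha_i$, whereas
$\alpha_j=\bar\alpha_j+m\theta(\gamma^\eps-\mu)$. In all cases
$\alpha_i\le2^{i+1}\mu$.

Every server is eventually used, so $\sum_{i\le j}Z_i$ describes the
servers that are free when block $j$ begins. Because the algorithm is
online, this measure is independent of $\eps$. Thus
$\sum_{i\le j}\beta_i=\sum_{i\le j}\bar\beta_i$. Setting
$\kappa=1/(2m\theta)$ and $\mu'=(\mu+\gamma^\eps)/2$, we obtain
\begin{equation}\label{eq:identity}
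 \mu'-\mu=\kappa(\alpha_j-\bar\alpha_j)
 =\sum_{i\le j}\kappa\big[(\bar\beta_i-\bar\alpha_i)-(\beta_i-\alpha_i)\big].
\end{equation}

We apply the Interleaving Lemma to \eqref{eq:identity}, for each value
of $\eps$. Both $\kappa\bar\alpha_i$ and $\kappa\alpha_i$ are at most
$M_i\mu$, where $M_i=2^{i-j}/\theta$. Put
$x_i=16\cdot2^{(i-j)/2}/\theta$. An index with $x_i>1$ keeps its own
term, with $L_i=\lceil x_i\rceil\le2x_i$. The terms with $x_i\le1$, if
any, are added together into a single term, for which $L=1$ and $M$ is
the sum of their $M_i$. The hypothesis of the lemma holds, since
\[ \sum_\ell\frac{M_\ell}{L_\ell}\le\sum_{i\le j}\frac{M_i}{x_i}
   \le\frac1{16}\sum_{r\ge0}2^{-r/2}\le\frac14 . \]
By subadditivity, the merged term satisfies \eqref{eq:blockcost} with
$V$ in place of $c_i$. Since $p\le2$, we have
$L_i^{1-1/p}\le(2x_i)^{1/2}$. Taking norms over $\eps$ gives
\[ \norm{\W(\mu,\mu')}\le2\kappa^{1/p}
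   \Big(\sum_{i\le j}(2x_i)^{1/2}c_i^{1/p}+V^{1/p}\Big). \]

Now use $\theta\ge\frac12\sqrt{k/m}$. It implies
$k\kappa\le\sqrt{k/m}\le1$, and so
$(k\kappa)^{1/p}\le(k/m)^{1/4}$. It also implies
$(2x_i)^{1/2}\le8\,(m/k)^{1/4}\,2^{(i-j)/4}$. Therefore
\[ k^{1/p}\norm{\W(\mu,\mu')}\le16\,A_j+2\,(k/m)^{1/4}V^{1/p}. \]
Finally, the Dilution Lemma with parameter $1/2$ gives
$\W(\gamma^\eps,\mu)\le4\,\W(\mu',\mu)$. Take the supremum over all
splittings.
\end{proof}

\begin{proof}[Proof of the Online Bound Theorem]
Suppose first that $\mu$ is finitely supported, and put
$f_l=2^{l/p}\,w(2^l)$ for $0\le l\le J$. The Elementary Bound gives
$f_l\le2V^{1/p}$. Let $l\le j\le J$. By the Witness Lemma,
\[ w(2^l)\le w(2^j)+\sum_{r=l}^{j-1}h(2^r). \]
Multiply by $2^{l/p}$, and bound every $h(2^r)$ by the Response Lemma
for the \emph{same} block $j$. Using $1/p\ge1/2$, we get
\begin{align*}
 f_l&\le2^{(l-j)/2}f_j+\sum_{r=l}^{j-1}2^{(l-r)/2}
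      \big(64A_j+8\cdot2^{(r-j)/4}V^{1/p}\big)\\
    &\le220\,A_j+53\cdot2^{(l-j)/4}\,V^{1/p}.
\end{align*}
The second line uses $\sum_{r\ge0}2^{-r/2}<3.42$ and
$\sum_{r\ge0}2^{-r/4}<6.3$.

We charge the scale $l$ to the block $j=\lceil(l+J)/2\rceil$, halfway
between $l$ and $J$. Each block is charged at most twice, and
$j-l\ge(J-l)/2$. Minkowski's inequality, \eqref{eq:young} and
$\sum_{r\ge0}2^{-r/8}\le13$ yield
\[ \Big(\sum_{l=0}^Jf_l^p\Big)^{1/p}
   \le(220\cdot2\cdot7+53\cdot13)\,V^{1/p}\le4000\,V^{1/p}. \]
Since $w$ is non-increasing, the terms $w(t)^p$ with $t<2^{J+1}$ add up
to at most $\sum_lf_l^p\le4000^2\,V$. There are fewer than $2^{J+1}$
other terms, and they add up to at most $2f_J^p\le8V$. This proves the
theorem for finitely supported measures.

For general $\mu$ and $\eta>0$, choose a finitely supported
$\tilde\mu$ with $\W(\mu,\tilde\mu)\le\eta$, and an optimal plan
between the two. On receiving a request $\tilde x$ drawn from
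$\tilde\mu$, draw $x$ from the plan conditioned on $\tilde x$, and use
the server that the given algorithm assigns to $x$. This is an online
algorithm for $\tilde\mu$, and by Minkowski's inequality its expected
cost is at most $(V^{1/p}+n^{1/p}\eta)^p$. Apply the finitely supported
case and let $\eta\to0$, using Lemma~\ref{lem:sampling}(ii).
\end{proof}

\section{Matching with an Unknown Distribution}\label{sec:algorithm}

It remains to achieve the cost $B$. \textsc{Fair-Bias} \cite{GGPW}
transports the request distribution onto the free servers, which keeps
the set of free servers uniformly random. We run it with the requests
seen so far in place of the distribution, and use the backward analysis
of Kesselheim, Radke, T\"onnis and V\"ocking \cite{KRTV}. For $p=1$,
Harada \cite{Har} already showed that knowledge of $\mu$ can be
dispensed with.

\begin{definition}
At step $t$, let $Q_t$ be the set of the first $t$ requests, including
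the current one $q_t$, and let $S_t$ be the set of the $n-t+1$ free
servers. The \emph{empirical algorithm} lists $Q_t$ in a fresh,
uniformly random order. From this list and $S_t$ it computes, by a
fixed method, an optimal plan $\pi_t$ between $\U_{Q_t}$ and
$\U_{S_t}$. It assigns $q_t$ to the server $s$ with probability
$t\,\pi_t(q_t,s)$.
\end{definition}

Requests and servers are treated as distinct even when their locations
coincide. Each step solves one transportation problem of size at most
$n\times n$. We write $\Alg$ for the expected cost.

\begin{lemma}[Algorithmic Bound]\label{lem:upper}
For every $p\ge1$, $\ \Alg\le3^{2p-1}B$.
\end{lemma}

\begin{proof}
Generate the requests by drawing $n$ labeled points from $\mu$ and
presenting them in uniformly random order. Condition on the points. We
show by induction that $S_t$ is a uniformly random subset of its size,
independent of $Q_{t-1}$. This is clear for $t=1$.

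Assume it holds at step $t$. Given the past, $q_t$ is uniform among the
labels outside $Q_{t-1}$. So $S_t$ is independent of $(Q_{t-1},q_t)$,
and hence of $(Q_t,q_t)$. It follows that, given $(Q_t,S_t)$, the label
$q_t$ is uniform in $Q_t$. Thanks to the random listing, it remains
uniform given $\pi_t$ as well. Thus, given $(Q_t,S_t,\pi_t)$, the pair
formed by $q_t$ and its server has law $\pi_t$. In particular the
server is uniform in $S_t$. Therefore $S_{t+1}$ is uniform given $Q_t$,
which completes the induction. We have also shown that step $t$ has
expected cost $\E\,\T(\U_{Q_t},\U_{S_t})$.

Now remove the conditioning, so that $\U_{Q_t}$ has the law of $\mu_t$.
By the triangle inequality and Lemma~\ref{lem:sampling}(iv) and (ii),
\begin{align*}
 \norm{\W(\U_{Q_t},\U_{S_t})}
 &\le w(t)+\W(\mu,\nu)+w_\nu(n-t+1)\\
 &\le w(t)+w(n-t+1)+3\,\W(\mu,\nu).
\end{align*}
Raising to the power $p$ and summing over $t$ gives
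\[ \Alg\le3^{p-1}\Big(2\sum_{t=1}^nw(t)^p+3^p\,n\,\T(\mu,\nu)\Big)
   \le3^{2p-1}B.\qedhere \]
\end{proof}

Our two results on matching follow from the bounds established so far.

\begin{theorem}[Optimality]\label{th:main}
Assume \textup{(H1)--(H3)} with $1\le p\le2$, and let $B$ be given by
\eqref{eq:B}. The empirical algorithm satisfies
\[ 10^{-8}\,B\le\On\le\Alg\le27\,B . \]
\end{theorem}

\begin{proof}
The Elementary Bound and the Online Bound Theorem give
$B\le(1+2\cdot10^7)\,\On$. The last inequality is the Algorithmic
Bound.
\end{proof}

\begin{theorem}[Competitive Ratio]\label{th:ratio}
Let $p\ge1$ and $n\ge2$, and put
\[ \rho_p(n)=\begin{cases}1&\text{if }p<2,\\ \log n&\text{if }p=2,\\
   n^{p/2-1}&\text{if }p>2.\end{cases} \]
There are constants $C_p,C'_p>0$, depending only on $p$, such that
$\Alg\le C_p\,\rho_p(n)\,\Off$ on every instance satisfying
\textup{(H1)--(H3)}, and $\On\ge C'_p\,\rho_p(n)\,\Off>0$ on some
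instance with $X=[0,1]$.
\end{theorem}

\begin{proof}
By the Scaling Theorem and the Elementary Bound,
\[ B\le\Off+(8p)^p\,w(n)^p\sum_{t=1}^n\Big(\frac nt\Big)^{p/2}
   \le\Big(1+\frac{(16p)^p}n\sum_{t=1}^n\Big(\frac nt\Big)^{p/2}\Big)\Off . \]
The last factor is $O_p(\rho_p(n))$, and the Algorithmic Bound gives
the first claim.

For the second, let $\mu$ be uniform on $[0,1]$ and place the servers
at the points $(2i-1)/(2n)$. Then $\W(\mu,\nu)\le1/(2n)$. It is
classical that $w(n)=O_p(n^{-1/2})$ \cite{BL}, so
$0<\Off=O_p(n^{1-p/2})$. For $p<2$ the claim is just $\On\ge\Off$. For
$p=2$, the Scaling Theorem gives $w(t)\ge w(1)/(16\sqrt t)$, so
$\On=\Omega(\log n)$ by the Online Bound Theorem. For $p>2$, the
Elementary Bound with $t=1$ gives $\On\ge2^{-p}w(1)^p$, a positive
constant.
\end{proof}

\section{Discussion}\label{sec:discussion}

The Optimality Theorem converts any two-sided estimate of the sampling
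error into the order of the optimal online cost. Take $p=2$, and let
the servers also be drawn independently from $\mu$. The mean of
$n\,\T(\mu,\nu)$ is then $n\,w(n)^2\le\sum_tw(t)^2$, so the mean
optimal online cost is $\Theta(\sum_{t\le n}w(t)^2)$. Known rates give
the following orders of magnitude.

\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{llll}
\hline
Measure $\mu$ & $w(t)^2$ & Offline cost & Online cost\\
\hline
Uniform on $[0,1]$ \cite{BL} & $1/t$ & $1$ & $\log n$\\
Gaussian on $\R$ \cite{BL} & $(\log\log t)/t$ & $\log\log n$ & $\log n\,\log\log n$\\
Uniform on $[0,1]^2$ \cite{AKT,AST} & $(\log t)/t$ & $\log n$ & $\log^2n$\\
Gaussian on $\R^2$ \cite{Led,Tal} & $(\log^2t)/t$ & $\log^2n$ & $\log^3n$\\
\hline
\end{tabular}
\end{center}

\paragraph{Inner products}
In the model of \cite{CKKZ}, requests $x$ and servers $y$ are drawn
from two distributions $P$ and $Q$ on $\R^d$, which we take to have
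finite second moments, and a match earns $\langle x,y\rangle$. Suppose
that $Q$ is the image of $P$ under $\nabla\varphi$, where
$aI\preceq\nabla^2\varphi\preceq bI$ on $\R^d$ for some $0<a\le b$.
With $\varphi^*$ the convex conjugate, put
$D(x,y)=\varphi(x)+\varphi^*(y)-\langle x,y\rangle$. Every perfect
matching falls short of the benchmark
$n\,\E\langle x,\nabla\varphi(x)\rangle$, in expectation, by the
expected sum of $D$ over its pairs. Since $D$ is the Bregman divergence
of $\varphi^*$ between $y$ and $\nabla\varphi(x)$,
\[ \frac{|y-\nabla\varphi(x)|^2}{2b}\le D(x,y)\le
   \frac{|y-\nabla\varphi(x)|^2}{2a}. \]
The map $\nabla\varphi$ is a bijection, so we may apply the Optimality
Theorem to the requests $\nabla\varphi(x)$, whose law is $Q$. The least
possible total regret is therefore $\sum_{t\le n}w_Q(t)^2$, up to
factors depending only on $a$ and $b$.

\paragraph{Larger exponents}
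For $p>2$ the Elementary Bound still gives $B=O_p(\log n)\,\On$, so the
empirical algorithm is within a logarithmic factor of the best online
algorithm on every instance. In this range the proof of the Response
Lemma loses a factor $(m/k)^{1/2-1/p}$, and we do not determine $\On$
up to a constant. We leave this question open.

\end{document}
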